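\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\Mh{\widehat M}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Anosov diffeomorphisms and symplectic $4$-manifolds with torsion canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use symplectic topology to show that every transitive Anosov diffeomorphism of a closed $4$-manifold is topologically conjugate to a hyperbolic affine map of a flat manifold.
\end{abstract}

\subjclass[2020]{37D20; 57K43, 57K41}
\keywords{$4$-manifold, Anosov diffeomorphism, canonical class}

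\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is \emph{Anosov} if there are a continuous $Df$-invariant splitting $TM=E^u\oplus E^s$ and constants $C>0$ and $0<\nu<1$ such that
\begin{equation}\label{anosov}
\|Df^n|_{E^s}\|\le C\nu^n \quad\text{and}\quad \|Df^{-n}|_{E^u}\|\le C\nu^n \quad\text{for all } n\ge0 .
\end{equation}
It is \emph{transitive} if it has a dense orbit. The classical examples are the hyperbolic affine maps of tori, of nilmanifolds, and of their finite quotients. All of these are transitive. A conjecture going back to Anosov and Smale \cite{Sm} predicts that, up to topological conjugacy, there are no others.

Franks \cite{F} and Newhouse \cite{New} proved the conjecture when one of the two bundles has rank one, and this disposes of dimensions $2$ and $3$. Manning \cite{Ma} proved it when $M$ is already known to be an infranilmanifold. It also holds under strong hypotheses on $f$: when the spectrum is pinched \cite{BM}, when $f$ is symplectic with smooth $E^u$ and $E^s$ \cite{BL}, and when $f$ is an automorphism of a complex surface \cite{Gh}. Without such hypotheses, progress in dimension $4$ has consisted of excluding particular manifolds. For example, there is no transitive Anosov diffeomorphism of $S^2\times S^2$ (see \cite{RS,GR}), or of most manifolds which carry a Thurston geometry \cite{Neo}. As far as we know, even the simply connected case has remained open.

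Here we settle the conjecture for all transitive diffeomorphisms in dimension $4$.

\begin{thm}\label{main}
Let $f$ be a transitive $C^1$ Anosov diffeomorphism of a closed connected smooth $4$-manifold $M$. Then there is a homeomorphism from $M$ to a flat manifold which conjugates $f$ to an affine diffeomorphism with hyperbolic linear part. In particular, a finite cover of $M$ is homeomorphic to $T^4$.
\end{thm}

An Anosov diffeomorphism which preserves a volume form is transitive; so Theorem~\ref{main} classifies the volume preserving and the symplectic Anosov diffeomorphisms in dimension $4$. It also shows that no simply connected closed $4$-manifold, the $K3$ surface for instance, has a transitive Anosov diffeomorphism. We do not prove that every Anosov diffeomorphism of a $4$-manifold is transitive. That is now all that remains of the conjecture in this dimension.

The proof rests on one observation. Suppose that $E^u$ and $E^s$ are oriented and have rank $2$. The currents of Ruelle and Sullivan \cite{RS} provide closed $2$-forms $\alpha$ and $\beta$ which are positive on $E^u$ and $E^s$ respectively. For large $n$ the two forms $(f^n)^*\alpha\pm\beta$ turn out to be symplectic, with opposite orientations and with $f$-invariant canonical classes. This is in the spirit of Thurston's symplectic forms on surface bundles \cite{Th}, of Mitsumatsu's construction for Anosov flows on $3$-manifolds \cite{Mi}, and of the symplectic pairs of Bande and Kotschick \cite{BK}. No smoothness of $E^u$ or $E^s$ is needed. Seiberg--Witten theory then bounds the Betti numbers of all finite covers of $M$. With this bound in hand, fixed point counts of the kind used by Hirsch \cite{H} and Manning \cite{Ma} identify the manifold and the map.

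Before starting, we record what is needed from gauge theory. Write $e(X)$ for the Euler characteristic of a closed oriented $4$-manifold $X$ and $\sign(X)=b^+-b^-$ for its signature. A symplectic form $\omega$ orients $X$ and has a first Chern class $c_1(\omega)$, the negative of the canonical class, with $c_1(\omega)^2=2e(X)+3\sign(X)$. One calls $X$ \emph{rational or ruled} if it is obtained from $\mathbf{CP}^2$, or from an $S^2$-bundle over a closed oriented surface, by blowing up $k\ge0$ points.

\begin{thm}\label{SW}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold.
\begin{enumerate}
\item[(a)] {\rm(Taubes \cite{T1,T2}, Liu \cite{Liu}, Ohta--Ono \cite{OO})} If $c_1(\omega)\cdot[\omega]=0$, then either $c_1(\omega)$ is torsion, or $b^+(X)=1$ and $X$ is rational or ruled.
\item[(b)] {\rm(Bauer \cite{Ba}, Li \cite{Li})} If $c_1(\omega)$ is torsion, then $b_1(X)\le4$.
\end{enumerate}
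\end{thm}

For $b^+>1$, part (a) is the equality case of Taubes' inequality $c_1(\omega)\cdot[\omega]\le0$. For $b^+=1$, the cited results say that a minimal symplectic manifold which is not rational or ruled has $c_1\cdot[\omega]\le0$ and $c_1^2\ge0$. Blowing up strictly decreases $c_1\cdot[\omega]$. So if $X$ is not rational or ruled, it is minimal, and $c_1(\omega)$ is a class of nonnegative square in the negative definite space $[\omega]^\perp$; hence it is torsion.

\section{Invariant foliations and symplectic forms}\label{forms}

We shall use the following standard facts about an Anosov diffeomorphism $f$ of a closed connected manifold; see \cite{Bo} and \cite[Chapter 18]{KH}. It is structurally stable. It satisfies the closing lemma: for each $\varepsilon>0$ there is a $\delta>0$ such that every periodic $\delta$-pseudo-orbit is $\varepsilon$-shadowed by a periodic orbit. Transitivity, topological mixing, and density of the periodic points are equivalent. When they hold, there are positive constants $c$ and $\lambda$ with
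\begin{equation}\label{bowen}
c^{-1}\lambda^n\le\#\Fix(f^n)\le c\,\lambda^n\quad\text{for all large } n.
\end{equation}

All covers will be connected. Since $\pi_1(M)$ has only finitely many subgroups of a given index, some power of $f$ lifts to any given finite cover. Density of periodic points, and hence transitivity, passes to powers and to such lifts.

Now let $f$ be as in Theorem~\ref{main}. By structural stability we may take $f$ to be $C^\infty$. Neither $E^u$ nor $E^s$ is zero, because a diffeomorphism cannot change the total volume of $M$. If one of them has rank one, then $f$ is conjugate to a hyperbolic automorphism of $T^4$ by \cite{F,New}. So both may be assumed to have rank $2$.

Call a pair $(M,f)$ \emph{admissible} if $f$ is a transitive $C^\infty$ Anosov diffeomorphism of a closed connected $4$-manifold $M$, the bundles $E^u$ and $E^s$ are oriented of rank $2$, and $Df$ preserves both orientations. A finite cover and a power make our pair admissible. Further powers, and lifts to further finite covers, keep it so. We work with admissible pairs until the end of Section~\ref{conj}, where we return to the original map.

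Fix a continuous Riemannian metric in which $E^u$ and $E^s$ are orthogonal, and let $\xi^u$ and $\xi^s$ be the unit bivector fields which orient them. Orient $M$ by $\xi^u\wedge\xi^s$, and fix a smooth positive volume form $\vol$. The first lemma belongs to Sullivan's theory of foliation cycles \cite{Su}; we include the proof.

\begin{lem}\label{taut}
There are smooth closed $2$-forms $\alpha$ and $\beta$ on $M$ with $\alpha(\xi^u)>0$ and $\beta(\xi^s)>0$ at every point.
\end{lem}

\begin{proof}
Because $f$ is mixing, its stable foliation has a holonomy invariant transverse measure which is positive on nonempty open sets. Ruelle and Sullivan \cite{RS} show that integrating over the oriented stable leaves against this measure gives a closed current. In other words, there is a finite positive measure $\mu$ on $M$, of full support, such that
\[ P(\eta)=\int_M\eta(\xi^s)\,d\mu \]
vanishes on all exact $2$-forms $\eta$.

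We smooth $P$. Choose vector fields $X_1,\dots,X_N$ which span every tangent space, and for $t\in\R^N$ let $\phi_t$ be the time-one map of $\sum t_iX_i$. On a small ball $B$ about $0\in\R^N$ each map $t\mapsto\phi_t(x)$ is a submersion, and by uniform continuity
\begin{equation}\label{pos}
\vol\bigl(D\phi_t(\xi^s_x)\wedge\xi^u_{\phi_t(x)}\bigr)>0\quad\text{for all } t\in B,\ x\in M.
\end{equation}
Let $\rho\ge0$ be smooth, with compact support in $B$ and with $\rho(0)>0$. The current
\[ P'(\eta)=\int_B\rho(t)\,P(\phi_t^*\eta)\,dt \]
also vanishes on exact forms. For fixed $x$, integrate $\rho(t)\,D\phi_t(\xi^s_x)\,dt$ along the fibers of $t\mapsto\phi_t(x)$. The result is $\zeta_x\vol$, where $\zeta_x$ is a smooth bivector field which depends continuously on $x$ in the $C^\infty$ topology. Thus $\zeta=\int\zeta_x\,d\mu(x)$ is smooth, and
\[ P'(\eta)=\int_M\eta(\zeta)\vol=\int_M\alpha\wedge\eta,\qquad\text{where } \alpha=\vol(\zeta\wedge\,\cdot\,). \]
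Since $P'$ vanishes on exact forms, $\alpha$ is closed. By \eqref{pos}, $\vol(\zeta_x(y)\wedge\xi^u_y)$ is nonnegative for all $x$ and $y$, and it is positive when $x$ is near $y$. As $\mu$ has full support, $\alpha(\xi^u_y)>0$. The same construction for $f^{-1}$ gives $\beta$.
\end{proof}

Let $J_n(x)$ be the Jacobian of $Df^n\colon E^u_x\to E^u_{f^n(x)}$. By \eqref{anosov}, both singular values of this map are at least $C^{-1}\nu^{-n}$. Therefore
\begin{equation}\label{J}
\|Df^n|_{E^u_x}\|\le C\nu^nJ_n(x)\quad\text{and}\quad 1\le C^2\nu^{2n}J_n(x).
\end{equation}

\begin{prop}\label{symp}
Let $(M,f)$ be admissible. There are symplectic forms $\omega_+$ and $\omega_-$ on $M$ such that:
\begin{enumerate}
\item[(i)] $\omega_+$ induces the given orientation and $\omega_-$ the opposite one;
\item[(ii)] $f^*c_1(\omega_\pm)=c_1(\omega_\pm)$;
\item[(iii)] $z\cdot[\omega_\pm]=0$ for every $z\in H^2(M;\R)$ with $f^*z=z$ or $f^*z=-z$.
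\end{enumerate}
\end{prop}

\begin{proof}
Take $\alpha$ and $\beta$ from Lemma~\ref{taut}. Since $J_k\to\infty$ uniformly, for a large even $k$ the closed form $(f^k)^*\alpha-\alpha$ is again positive on $\xi^u$. Likewise $(f^{-k})^*\beta-\beta$ is positive on $\xi^s$. Replace $\alpha$ and $\beta$ by these two forms. If $z$ is as in (iii), then $(f^k)^*z=z$. Because $f^*$ preserves the intersection form, $z$ is orthogonal to the new $[\alpha]$ and $[\beta]$, and so also to $(f^n)^*[\alpha]$ for every $n$. Set
\[ \alpha_n=(f^n)^*\alpha,\qquad \omega_\pm=\alpha_n\pm\beta . \]
These forms are smooth and closed, and they satisfy (iii).

Let $a=\alpha(\xi^u)$ and $b=\beta(\xi^s)$; these are positive continuous functions. In the estimates below, the implied constants depend neither on $n$ nor on the point. We have $\alpha_n(\xi^u)=(a\circ f^n)J_n$. For unit vectors $u\in E^u$ and $s\in E^s$, \eqref{anosov} and \eqref{J} give
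\[ \alpha_n(u,s)=O(\nu^{2n}J_n),\qquad \alpha_n(\xi^s)=O(\nu^{2n})=O(\nu^{2n}J_n). \]
Evaluate $4$-forms on $\xi^u\wedge\xi^s$. Since $\beta$ is bounded, we obtain
\[ \alpha_n\wedge\beta=J_n\bigl((a\circ f^n)\,b+O(\nu^{2n})\bigr),\qquad \beta\wedge\beta=O(1)=O(\nu^{2n}J_n). \]
For the remaining term we use the identity $\alpha_n\wedge\alpha_n=(f^n)^*(\alpha\wedge\alpha)$. The full Jacobian of $f^n$ is $J_n$ times the Jacobian along $E^s$, and the latter is at most $C^2\nu^{2n}$. Hence $\alpha_n\wedge\alpha_n=O(\nu^{2n}J_n)$ as well. Altogether,
\[ \omega_\pm\wedge\omega_\pm=J_n\bigl(\pm2\,(a\circ f^n)\,b+O(\nu^{2n})\bigr). \]
As $a$ and $b$ are bounded below, for large $n$ both forms are symplectic and (i) holds.

For large $n$ we also have $\omega_\pm(\xi^u)=(a\circ f^n)J_n+O(1)>0$. So $E^u$ is a continuous symplectic subbundle of $(TM,\omega_\pm)$. Its symplectic complement projects isomorphically onto $E^s$ along $E^u$. By (i) this projection preserves orientation for $\omega_+$ and reverses it for $\omega_-$. Thus $c_1(\omega_\pm)$ is the Euler class of $E^u$ plus or minus that of $E^s$. Both Euler classes are fixed by $f^*$, and (ii) follows.
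\end{proof}

\begin{lem}\label{rank}
If $b^+(M)=1$ or $b^-(M)=1$, then the cup product $\Lambda^2H^1(M;\Q)\to H^2(M;\Q)$ does not have rank one.
\end{lem}

\begin{proof}
Otherwise its image is spanned by a nonzero class $z=x\cup y$, and $z^2=0$. The line $\Q z$ is invariant under $f^*$, which is an automorphism of the integral lattice; so $f^*z=\pm z$. By Proposition~\ref{symp}(iii), $z$ is orthogonal to both $[\omega_+]$ and $[\omega_-]$. But one of these two classes has a definite orthogonal complement, which contains no nonzero class of square $0$.
\end{proof}

We now apply Theorem~\ref{SW}. By (ii) and (iii), $c_1(\omega_\pm)\cdot[\omega_\pm]=0$. Consider either form, and give $M$ the orientation which it induces. Then either $c_1$ is torsion, or else $b^+=1$ and $c_1$ lies in a negative definite subspace. In both cases $c_1^2\le0$. In terms of the original orientation, this says that
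\begin{equation}\label{ineq}
2e(M)+3\sign(M)\le0\quad\text{and}\quad 2e(M)-3\sign(M)\le0 .
\end{equation}
So $e(M)\le0$. Since $b^+$ and $b^-$ are both positive, $b_1(M)\ge2$.

If one of the classes $c_1(\omega_\pm)$ were not torsion, then $M$, with one of its orientations, would be a blown up $S^2$-bundle over a surface of positive genus. Such a manifold has $b^+=1$, and its cup product on $H^1$ has rank one. Lemma~\ref{rank} rules this out. Hence both classes are torsion, equality holds in \eqref{ineq}, and $e(M)=0$. The pullback of $\omega_+$ to any finite cover again has torsion first Chern class; so Theorem~\ref{SW}(b) applies to the cover too. We have proved:

\begin{prop}\label{betti}
If $(M,f)$ is admissible, then every finite cover $M'$ of $M$ satisfies $2\le b_1(M')\le4$ and $b_2(M')=2b_1(M')-2$. \qed
\end{prop}

\section{Fixed points in finite covers}\label{fixed}

Replace $M$ by a finite cover whose first Betti number is as large as possible, and $f$ by a lift of a suitable power. After taking one more power, we may assume that $f$ has a fixed point $p$. Write
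\[ \pi=\pi_1(M,p),\qquad H=H_1(M;\Z)/\text{torsion}\cong\Z^r,\qquad 2\le r\le4, \]
and let $\varphi$ and $A$ be the automorphisms of $\pi$ and $H$ induced by $f$.

Any finite cover $M'\to M$ induces an injection on rational cohomology. By the choice of $M$, the two manifolds have the same $b_1$. By duality and Proposition~\ref{betti} they then have the same $b_3$ and $b_2$. Thus
\begin{equation}\label{iso}
H^*(M;\Q)\to H^*(M';\Q)\ \text{ is an isomorphism for every finite cover } M'\to M .
\end{equation}

Every fixed point of $f^n$, $n\ge1$, has index $+1$. Indeed, let $B^u$ and $B^s$ be the two blocks of $Df^n$ at such a point. The eigenvalues of $B^s$ and of $(B^u)^{-1}$ lie inside the unit circle, and $B^u$ is a $2\times2$ matrix of positive determinant. So $\det(I-B^s)$ and $\det(I-B^u)=\det B^u\cdot\det(I-(B^u)^{-1})$ are both positive. Therefore $\#\Fix(f^n)$ equals the Lefschetz number $L(f^n)$.

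\begin{lem}\label{lifts}
Let $n\ge1$.
\begin{enumerate}
\item[(a)] Every lift of $f^n$ to a finite cover of $M$ has exactly $\#\Fix(f^n)$ fixed points. In particular, it has at least one.
\item[(b)] If $N$ is a $\varphi$-invariant normal subgroup of finite index in $\pi$, then $\varphi^n$ fixes at most $\#\Fix(f^n)$ elements of $\pi/N$.
\end{enumerate}
\end{lem}

\begin{proof}
A lift $g$ of $f^n$ is admissible; so $\#\Fix(g)=L(g)$. The isomorphism \eqref{iso} intertwines $(f^n)^*$ and $g^*$; so $L(g)=L(f^n)$. This proves (a).

For (b), take the cover which belongs to $N$, and let $g$ be the lift of $f^n$ fixing the base point $p'$ above $p$. Then $g(\gamma p')=\varphi^n(\gamma)p'$ for $\gamma\in\pi/N$. Distinct elements fixed by $\varphi^n$ therefore give distinct fixed points of $g$.
\end{proof}

The first assertion of the next proposition is a version of a theorem of Hirsch \cite{H}.

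\begin{prop}\label{roots}
No eigenvalue of $A$ is a root of unity, and $r\ne2$.
\end{prop}

\begin{proof}
If some eigenvalue were a root of unity, then a power $A^n$ would fix a primitive vector of $H$. It would then fix at least $m$ elements of $H/mH$ for every $m$, contrary to Lemma~\ref{lifts}(b).

Suppose that $r=2$. Then $b_2(M)=2$ and $b^+=b^-=1$. As $\Lambda^2H^1(M;\Q)$ is one-dimensional, Lemma~\ref{rank} shows that the cup product on $H^1(M;\Q)$ is zero. Let $\gamma_2=[\pi,\pi]$ and $\gamma_3=[\pi,\gamma_2]$. The five-term exact sequence of the abelianization of $\pi$ gives an exact sequence
\[ H_2(M;\Q)\to\Lambda^2H_1(M;\Q)\to(\gamma_2/\gamma_3)\otimes\Q\to0 \]
whose first map is dual to the cup product. So $\gamma_2/\gamma_3$ has rank one.

Let $\Gamma$ be the quotient of the nilpotent group $\pi/\gamma_3$ by its torsion subgroup. Then $\varphi$ acts on $\Gamma$, and $[\Gamma,\Gamma]$ is infinite cyclic. Hence $\varphi^2$ fixes each element of $[\Gamma,\Gamma]$. Since $\Gamma$ is finitely generated and residually finite, $[\Gamma,\Gamma]$ has arbitrarily large images in quotients of $\Gamma$ by characteristic subgroups of finite index. This again contradicts Lemma~\ref{lifts}(b).
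\end{proof}

\section{The free abelian cover}

In this section we show that $M$ has the rational cohomology ring of $T^4$. Let $\Mh\to M$ be the cover with deck group $H$, let $R=\C[H]$, and let $\T=\Hom(H,\C^*)$ be the algebraic torus whose coordinate ring is $R$. A triangulation of $M$ makes $C_*=C_*(\Mh;\C)$ a bounded complex of finitely generated free $R$-modules.

We need two facts from algebraic geometry. An irreducible closed subvariety of a complex algebraic torus which is preserved by no nontrivial translation is of logarithmic general type \cite{I1,Ab}. A variety of logarithmic general type has a finite automorphism group \cite[Chapter 11]{I2}. The consequence which we draw from them about invariant subvarieties is well known; compare \cite{PR}.

\begin{lem}\label{finite}
The vector space $H_*(\Mh;\C)$ is finite-dimensional.
\end{lem}

\begin{proof}
Let $V\subset\T$ be the support of the finitely generated $R$-module $H_*(\Mh;\C)$. This is a Zariski closed set, and we must show that it is finite. A bounded complex of finitely generated free modules over a local ring is acyclic exactly when its reduction modulo the maximal ideal is acyclic. Hence
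\[ V=\{\chi\in\T : H_*(M;\C_\chi)\ne0\}. \]
The complex homology of the finite cover $\Mh/mH$ is the direct sum of the groups $H_*(M;\C_\chi)$ with $\chi^m=1$. So, by \eqref{iso}, the trivial character is the only torsion point of $V$.

The automorphism $\theta(\chi)=\chi\circ A$ of $\T$ preserves $V$. Let $W$ be an irreducible component of $V$, and replace $\theta$ by a power which preserves $W$. The closed subgroup $S=\{s\in\T: sW=W\}$ is then $\theta$-invariant. By Proposition~\ref{roots}, for each $k\ge1$ the endomorphism $\chi\mapsto\theta^k(\chi)\chi^{-1}$ of $\T$ is surjective. It is therefore surjective on the torus $\T/S$, and so the fixed points of $\theta^k$ in $\T/S$ form a finite subgroup.

No nontrivial translation of $\T/S$ preserves $W/S$. By the two facts above, some power of $\theta$ fixes $W/S$ pointwise. Hence $W/S$ is a single torsion point of $\T/S$. Thus $W$ is a coset of $S$, and since $W$ is irreducible, $S$ is a subtorus. Because $S$ is divisible, $W=wS$ for a torsion point $w$ of $\T$. If $S$ had positive dimension, $W$ would contain infinitely many torsion points. So $W$ is a point.
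\end{proof}

Poincar\'e duality identifies $H_i(\Mh;\C)$, as a vector space, with $H^{4-i}(\Hom_R(C_*,R))$. The latter is computed by the universal coefficient spectral sequence, with $E_2^{jk}=\Ext^j_R(H_k(\Mh;\C),R)$. For an $R$-module $N$ of finite dimension over $\C$, the group $\Ext^j_R(N,R)$ vanishes when $j\ne r$ and has the same dimension as $N$ when $j=r$. (This follows from the Koszul resolution if $\dim N=1$, and by induction on the length in general.) So by Lemma~\ref{finite} the spectral sequence has just one nonzero column, and
\begin{equation}\label{dual}
\dim H_i(\Mh;\C)=\dim H_{4-r-i}(\Mh;\C)\quad\text{for all } i.
\end{equation}
This is the analogue for $\Z^r$ of Milnor's duality theorem for infinite cyclic covers \cite{Mil}.

\begin{prop}\label{torus}
We have $r=4$, and $H^*(M;\Q)$ is the exterior algebra on $H^1(M;\Q)$. Consequently $\#\Fix(f^n)=\det(I-A^n)$ for all $n\ge1$.
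\end{prop}

\begin{proof}
Suppose that $r=3$; so $b_2(M)=4$. The characteristic polynomial of $A$ is a monic integral cubic with constant term $\pm1$, and neither $1$ nor $-1$ is a root. It is therefore irreducible. Since $\Lambda^2H^1(M;\Q)$ is isomorphic to $H\otimes\Q$ with $f^*$ acting as $\pm A^{-1}$, it has no proper nonzero invariant subspace. So the cup product $\Lambda^2H^1(M;\Q)\to H^2(M;\Q)$ is either injective or zero. Its image is isotropic because $\Lambda^4H^1(M;\Q)=0$, and an isotropic subspace of $H^2(M;\Q)$ has dimension at most $2$. Hence the cup product is zero. Now the five-term sequence of the cover $\Mh\to M$ contains the exact segment
\[ H_2(M;\Q)\to\Lambda^2(H\otimes\Q)\to H_1(\Mh;\Q)_H , \]
in which the first map is dual to the cup product. Thus $\dim H_1(\Mh;\Q)\ge3$. But by \eqref{dual} this dimension is $1$.

So $r\ne3$, and Proposition~\ref{roots} leaves $r=4$. By \eqref{dual}, $H_i(\Mh;\Q)=0$ for $i>0$. The spectral sequence of the cover then gives $H^*(M;\Q)\cong H^*(H;\Q)=\Lambda^*H^1(M;\Q)$. It follows that $L(f^n)=\det(I-A^n)$.
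\end{proof}

\section{Construction of the conjugacy}\label{conj}

We shall compare $f$ with the automorphism $A$ of the torus $T^4=(H\otimes\R)/H$. The first step is Manning's argument \cite{Ma}.

\begin{lem}
No eigenvalue of $A$ has absolute value $1$.
\end{lem}

\begin{proof}
Let $\mu_1,\dots,\mu_4$ be the eigenvalues, and set
\[ \ell=\prod_{|\mu_i|>1}|\mu_i|,\qquad q_n=\prod_{|\mu_i|=1}|1-\mu_i^n| . \]
Each $q_n$, $n\ge1$, is positive by Proposition~\ref{roots}. By Proposition~\ref{torus}, $\#\Fix(f^n)=(1+o(1))\,\ell^nq_n$. So \eqref{bowen} shows that $q_{n+1}/q_n$ is bounded. Suppose that there are eigenvalues on the unit circle, and choose $n_j\to\infty$ so that $\mu_i^{n_j}\to1$ for all of them. Then $q_{n_j}\to0$ while $q_{n_j+1}\to q_1>0$, a contradiction.
\end{proof}

Next we construct Franks' semiconjugacy \cite{F}. Write the action of $H$ on $\Mh$ additively, and choose a lift $\hat f$ of $f$; so $\hat f(x+v)=\hat f(x)+Av$ for $v\in H$. Integrating closed $1$-forms gives a continuous map $g\colon\Mh\to H\otimes\R$ with $g(x+v)=g(x)+v$. The difference $w=g\circ\hat f-Ag$ descends to $M$. Split it as $w=w^++w^-$ along the expanding and contracting subspaces of $A$. The series
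\[ u=\sum_{j\ge0}A^{-j-1}\,w^+\circ f^j-\sum_{j\ge1}A^{j-1}\,w^-\circ f^{-j} \]
converges uniformly on $M$, and $u\circ f-Au=-w$. Therefore $\hat h=g+u$ satisfies
\[ \hat h(x+v)=\hat h(x)+v,\qquad \hat h\circ\hat f=A\hat h . \]
It descends to a continuous map $h\colon M\to T^4$ with $h\circ f=A\circ h$.

\begin{lem}\label{periodic}
The map $h$ is injective on the set of periodic points of $f$.
\end{lem}

\begin{proof}
Fix $n\ge1$. The subgroup $K=(A^n-I)H$ of $H$ is $A$-invariant and has finite index. For each $v\in H$, the map $x\mapsto\hat f^n(x)-v$ descends to a lift of $f^n$ to the finite cover $\Mh/K$. By Lemma~\ref{lifts}(a), this lift has a fixed point. So there are $x\in\Mh$ and $k\in K$ with $\hat f^n(x)=x+v+k$. The image of $x$ in $M$ is fixed by $f^n$. Applying $\hat h$ gives $(A^n-I)\hat h(x)=v+k$; that is,
\[ \hat h(x)\equiv(A^n-I)^{-1}v\pmod H . \]
Every fixed point of $A^n$ on $T^4$ has this form for some $v$. Thus $h$ maps $\Fix(f^n)$ onto $\Fix(A^n)$. By Proposition~\ref{torus} both sets have $|\det(I-A^n)|$ elements; so $h$ is injective on $\Fix(f^n)$. Any two periodic points lie in $\Fix(f^n)$ for a common $n$.
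\end{proof}

\begin{prop}\label{homeo}
The map $h\colon M\to T^4$ is a homeomorphism.
\end{prop}

\begin{proof}
The set $Z=\{(x,y)\in M\times M: h(x)=h(y)\}$ is compact and invariant under $f\times f$. Call a point of $Z$ \emph{chain recurrent} if, for every $\delta>0$, it lies on a periodic $\delta$-pseudo-orbit of $f\times f$ contained in $Z$.

We first check that a chain recurrent point $(x,y)$ lies on the diagonal. Since $A$ is hyperbolic, there is an $\varepsilon_0>0$ such that two full orbits of $A$ on $T^4$ which stay within $\varepsilon_0$ of each other coincide. Take $\varepsilon>0$ so small that $h$ sends $\varepsilon$-close points to $\varepsilon_0/2$-close points. Take $\delta$ from the closing lemma, and a periodic $\delta$-pseudo-orbit $(x_i,y_i)$ in $Z$ with $(x_0,y_0)=(x,y)$. There are periodic points $x'$ and $y'$ of $f$ whose orbits $\varepsilon$-shadow $(x_i)$ and $(y_i)$. As $h(x_i)=h(y_i)$ for all $i$, the orbits of $h(x')$ and $h(y')$ stay within $\varepsilon_0$ of each other. So $h(x')=h(y')$, and $x'=y'$ by Lemma~\ref{periodic}. Thus $x$ and $y$ are $2\varepsilon$-close. Since $\varepsilon$ can be arbitrarily small, $x=y$.

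Now let $z$ be any point of $Z$. Let $z_+$ and $z_-$ be accumulation points of its forward and backward orbits. They are chain recurrent, and so lie on the diagonal. Given $\delta$, follow the orbit of $z$ until it is close to $z_+$, and jump to $z_+$. Because $f$ is mixing, there is a $\delta$-pseudo-orbit in the diagonal from $z_+$ to $z_-$. From there, jump onto the backward orbit of $z$ and follow it to $z$. This shows that $z$ itself is chain recurrent.

Hence $Z$ is the diagonal, and $h$ is injective. By invariance of domain, $h$ is a homeomorphism onto $T^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(M_0,f_0)$ be the original pair. We have found a finite cover $M\to M_0$ and a lift $f$ of a positive power of $f_0$ to which Proposition~\ref{homeo} applies. Since $h$ induces the projection $\pi\to H$, this projection is an isomorphism. So $\Mh$ is the universal cover of $M_0$, and $\hat h$ identifies it with $H\otimes\R=\R^4$.

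Under this identification, the deck group $\Pi$ of $M_0$ is a group of homeomorphisms of $\R^4$ which contains the lattice of translations $H$ with finite index. Let $G$ be the group of all lifts of all powers of $f_0$. Then $G/\Pi\cong\Z$, and $G$ contains the linear map $A$. We claim that every element of $G$ is affine.

Choose a subgroup $H_0\subset H$ of finite index which is characteristic in $\Pi$, and hence normal in $G$. The group $G/H_0$ has the finite normal subgroup $\Pi/H_0$, with quotient $\Z$. Only finitely many of its automorphisms induce the identity on this quotient. So some power $B=A^m$, $m\ge1$, is central in $G/H_0$. Given $\psi\in G$, there is then a $v\in H_0$ with
\[ \psi(Bx)=B\psi(x)+v\quad\text{for all } x\in\R^4 . \]
Since $\psi$ normalizes $H_0$, we can write $\psi=L+\tau$, where $L$ is linear and $\tau$ is $H_0$-periodic, hence bounded. Substituting, we find that the linear map $LB-BL$ is bounded. So it is zero, and $\tau(Bx)=B\tau(x)+v$. Therefore
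\[ B^j\bigl(\tau(x)-\tau(y)\bigr)=\tau(B^jx)-\tau(B^jy)\quad\text{for all } j\in\Z . \]
The right side is bounded and $B$ is hyperbolic; so $\tau$ is constant. This proves the claim.

The linear parts of the elements of $\Pi$ form a finite group, which preserves some inner product. Thus $\R^4/\Pi$ is a flat manifold. The map $\hat h$ induces a homeomorphism $M_0\to\R^4/\Pi$, and this conjugates $f_0$ to an affine diffeomorphism. Finally, the powers of $A$ have finite index in $G/H_0$. So the linear part of a lift of $f_0$ has a positive power in common with $A$, and it is hyperbolic.
\end{proof}

Two questions are left open. One is whether transitivity can be dropped. Without it we do not know how to produce the forms of Lemma~\ref{taut}, since the Ruelle--Sullivan current of an attractor might be null-homologous. The other is whether the cover in Proposition~\ref{homeo} must be diffeomorphic to $T^4$. By Section~\ref{forms}, an exotic example would be symplectic with torsion canonical class in both orientations.

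\end{document}
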